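\documentclass[11pt]{amsart}
\usepackage[text={14.5cm,22.8cm},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Global weak solutions with large vortex filament data]{Global weak solutions for the Navier-Stokes equations with large vortex filament data, in the whole space and the half-space}
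\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global weak solutions of the Navier-Stokes equations, in $\R^3$ and in $\R^3_+$ with the no-slip condition, for arbitrarily large initial data in the scale-critical Morrey space modelled on weak $L^2$. The energy of such data need not be locally finite. They include every vortex filament whose length in each ball is bounded by a multiple of the radius, with any circulation, and with corners and crossings allowed. The key is a scale-invariant a priori bound. We renormalize the local energy and show that viscosity removes the excess energy before it can reach large scales. We also obtain self-similar solutions for all homogeneous data in weak $L^2$ of the sphere, and global smooth planar flows for large data in $L^{2,\infty}$.
\end{abstract}

\maketitle

\section{Introduction}

We study the Navier-Stokes equations
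\begin{equation}\label{e.nse}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\quad \dv u=0&&\mbox{in }\Omega\times(0,\infty),\\
&u=0&&\mbox{on }\partial\Omega\times(0,\infty),\\
&u(\cdot,0)=u_0&&\mbox{in }\Omega,
\end{aligned}
\right.
\end{equation}
where $\Omega=\R^3$ or $\Omega=\R^3_+$, for large data $u_0$ that are not locally square integrable.

Leray \cite{L34} built global weak solutions for data of finite energy. Lemari\'e-Rieusset \cite{LR02} localized the energy method and treated data in $L^2_{uloc}(\R^3)$ that decay at infinity. Maekawa, Miura and Prange \cite{MMP} carried this theory over to the half-space. The conditions at infinity have since been relaxed in several ways \cite{KT,FL,BKT,BKO}, but all these works start from $u_0\in L^2_{loc}$. Rougher data can be reached by the splitting method of Calder\'on \cite{Cal}, as in the work of Albritton and Barker \cite{AB} on critical Besov spaces. That method requires $u_0$ to be the sum of a field of finite energy and a field covered by perturbation theory.

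\smallskip

One of the basic objects of fluid mechanics escapes both approaches. A \emph{vortex filament} is a flow whose vorticity is carried by a curve. If the circulation is $\Gamma$, the speed at distance $d$ from the curve is about $\Gamma/(2\pi d)$. Each dyadic range of distances thus holds an energy of order $\Gamma^2$ per unit length, and the sum diverges. Subtracting a square integrable field does not reduce $\Gamma$.

Giga and Miyakawa \cite{GM} solved \eqref{e.nse} in $\R^3$ when the initial vorticity is a measure satisfying
\begin{equation}\label{e.GM}
|\omega_0|(B_r(x))\le\Gamma r\qquad\mbox{for all }x\in\R^3,\ r>0,
\end{equation}
and $\Gamma$ is small. For large $\Gamma$, the known results rest on symmetry, as for planar flows \cite{GMO} and circular rings \cite{FS,GS}, or on the stability of the Oseen vortex. By the latter method, Bedrossian, Germain and Harrop-Griffiths \cite{BGH} treated perturbations of a straight filament and, locally in time, smooth closed curves without self-intersections. To our knowledge, no a priori bound was known for a general filament of large circulation, such as a polygon or two crossing lines. Scale invariance alone does not provide one: Palasek \cite{Pal} showed that data bounded in $BMO^{-1}$ can produce arbitrarily large solutions. See also \cite{CH} for other recent work on data of infinite energy.

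\smallskip

We prove such a bound, and global existence, for a class of data that contains all of \eqref{e.GM}. No smallness, symmetry or smoothness is assumed, and a no-slip wall is allowed.

\subsection{Definition of critical local energy solutions}

Write $\Omega_r(x):=\Omega\cap B_r(x)$. Let $\M$ be the space of vector fields $f$ on $\Omega$ for which
\begin{equation*}
\|f\|_{\M}:=\sup_{x\in\overline\Omega,\ r>0,\ \lambda>0}\ \lambda\, r^{-\frac12}\,\big|\{y\in\Omega_r(x):|f(y)|>\lambda\}\big|^{\frac12}<\infty .
\end{equation*}
Let $\M_\sigma$ consist of those $f\in\M$ such that $\int_\Omega f\cdot\nabla\varphi=0$ for all $\varphi\in C_c^\infty(\overline\Omega)$. The space $\M$ contains $L^{3,\infty}$ and the critical Morrey space, defined by $\sup_{x,r}r^{-1}\int_{\Omega_r(x)}|f|^2<\infty$. It is not contained in $L^2_{loc}$. We denote by $\PP$ the Helmholtz-Leray projection and by $S(t)$ the Stokes semigroup. Their action on $\M$ is described in Section \ref{sec.linear}.

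\begin{definition}\label{def.sol}
Let $u_0\in\M_\sigma$ and $v(t):=S(t)u_0$. A pair $(u,p)$ is a \emph{critical local energy solution} of \eqref{e.nse} if the following conditions hold.

\noindent(i) The field $w:=u-v$ is divergence-free, vanishes on $\partial\Omega$, and satisfies
\begin{equation*}
\E(u):=\sup_{x\in\overline\Omega,\ t>0,\ r\ge\sqrt t}\ \frac1r\bigg(\esssup_{t/2<s<t}\int_{\Omega_r(x)}|w(s)|^2+\int_{t/2}^t\int_{\Omega_r(x)}|\nabla w|^2\bigg)<\infty .
\end{equation*}

\noindent(ii) For all $t>0$,
\begin{equation}\label{e.mild}
w(t)=-\int_0^tS(t-s)\PP(u\cdot\nabla u)(s)\,ds,
\end{equation}
and $p=p_v+p_w$, where $p_v$ and $p_w$ are the Stokes pressures associated with $v$ and $w$.

\noindent(iii) For every nonnegative $\psi\in C^\infty_c(\R^3)$, in the sense of distributions on $(0,\infty)$,
\begin{equation}\label{e.lei}
\frac d{dt}\int_\Omega|u|^2\psi+2\int_\Omega|\nabla u|^2\psi\le\int_\Omega|u|^2\Delta\psi+\int_\Omega(|u|^2+2p)\,u\cdot\nabla\psi .
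\end{equation}
\end{definition}

\begin{remark}\label{rem.def}
By Step 1 in the proof of Proposition \ref{prop.flux}, condition (i) puts $u\cdot\nabla u$ in a weighted $L^{6/5}$ space down to $t=0$. Hence \eqref{e.mild} is meaningful, $w$ is continuous on $[0,\infty)$ with values in $L^{6/5}_{loc}(\overline\Omega)$, and $w(0)=0$. The pressure is locally in $L^{6/5}_tL^2_x$ for $t>0$, so \eqref{e.lei} is meaningful too. It follows that $(u,p)$ solves \eqref{e.nse} in the sense of distributions, and that $u(t)\to u_0$ in $L^m_{loc}(\overline\Omega)$ as $t\to0$, for every $m<2$.
\end{remark}

\subsection{Outline of the results}

Our main result is the following.

\begin{theorem}\label{th.exist}
Let $\Omega=\R^3$ or $\R^3_+$. For every $u_0\in\M_\sigma$, the system \eqref{e.nse} has a critical local energy solution on $\Omega\times(0,\infty)$.
\end{theorem}

It follows from an a priori estimate.

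\begin{theorem}\label{th.apriori}
There are absolute constants $C$ and $N$ such that every critical local energy solution satisfies
\begin{equation}\label{e.main}
\E(u)\le C\,(1+\|u_0\|_{\M})^N .
\end{equation}
\end{theorem}

Near a filament, \eqref{e.main} says that the flow differs from the linear evolution by a bounded amount of energy per unit length, at all times. The estimate applies to suitable Leray-Hopf solutions with regularized data, uniformly in the regularization (Lemma \ref{lem.LH}). Our solutions are limits of those. We draw three consequences.

\begin{corollary}[Vortex filaments]\label{cor.fil}
Let $\omega_0$ be a divergence-free vector measure on $\R^3$ satisfying \eqref{e.GM} for some $\Gamma<\infty$. There is $u_0\in\M_\sigma$ with $\nabla\times u_0=\omega_0$ in $\Omega$ and $\|u_0\|_\M\le C\Gamma$. Consequently \eqref{e.nse} has a critical local energy solution with initial vorticity $\omega_0|_\Omega$, and $\E(u)\le C(1+\Gamma)^N$.
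\end{corollary}

\begin{corollary}[Self-similar solutions]\label{cor.ss}
Let $u_0(y)=|y|^{-1}a(y/|y|)$ be solenoidal in $\Omega$, with $a\in L^{2,\infty}(\mathbb S^2\cap\Omega)$. Then $u_0\in\M_\sigma$, and \eqref{e.nse} has a critical local energy solution of the form $u(y,t)=t^{-1/2}U(y/\sqrt t)$ with $U\in C^\infty(\overline\Omega)$.
\end{corollary}

Here and below, solenoidal includes the vanishing of the normal trace. Large self-similar solutions go back to Jia and \v Sver\'ak \cite{JS} in $\R^3$, and to Korobkov and Tsai \cite{KoT} in $\R^3_+$. They were known for $a\in L^3$ in both domains \cite{BT}, and for $a\in L^2$ in $\R^3$ \cite{LR16,BT19}. Corollary \ref{cor.ss} covers a filament made of two half-lines, for every angle and every circulation.

\begin{corollary}[Planar flows]\label{cor.2d}
Let $D=\R^2$ or $\R^2_+$, and let $u_0\in L^{2,\infty}(D)$ be solenoidal. The Navier-Stokes equations in $D$, with the no-slip condition, have a global solution with data $u_0$ that is smooth for $t>0$ and satisfies
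\begin{equation*}
\sup_{t>0}\|u(t)-S(t)u_0\|^2_{L^2(D)}\le C\,(1+\|u_0\|_{L^{2,\infty}(D)})^N .
\end{equation*}
\end{corollary}

Unlike in \cite{GMO}, the vorticity need not be a measure. For large homogeneous data in $\R^2$, existence was proved recently in \cite{AGKR,GLX}.

We claim neither uniqueness nor, in three dimensions, smoothness of general solutions. Also, $\M$ is scale-invariant and does not contain all of $L^2$, so Theorem \ref{th.exist} complements the existence theorems of \cite{L34,LR02,MMP} and does not contain them.

\smallskip

Let us describe the mechanism behind Theorem \ref{th.apriori}. The usual energy estimate for $w$ contains the term $\int w\cdot\nabla v\cdot w$, where $|\nabla v|$ is of size $\Gamma/t$. For large $\Gamma$, Gronwall's lemma cannot be started at $t=0$. We work instead with the \emph{renormalized energy}
\begin{equation}\label{e.X}
X(t):=\int_\Omega\big(|u|^2-|v|^2\big)\phi ,
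\end{equation}
where $\phi$ is a localizing weight. The nonlinearity changes $X$ only through fluxes. Apart from these, in each dyadic time interval $X$ can gain at most what the linear flow dissipates, which is of order one per unit length. There are infinitely many such intervals, so we must show that viscosity removes energy at least as fast. Suppose that $w$ has energy $A\gg1$ per unit length.
\begin{enumerate}
\item Up to time $t$, fluxes do not carry this energy further than about $A\sqrt t$. So at most $e\approx A^2\sqrt t$ can gather in one place.
\item By \eqref{e.mild}, a packet of energy $e$ creates an energy at most $t^2e^2\ell^{-5}$ at wavelengths above $\ell$. So the energy of $w$ lies at wavelengths below $\ell\approx A^{2/5}\sqrt t$.
\item The dissipation in a dyadic time interval is then at least $At/\ell^2\approx A^{1/5}$ per unit length. For large $A$ this exceeds the supply.
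\end{enumerate}
The proof turns this count into a self-improvement: a bound with a large constant $A$ implies the same bound with $A/2$.

Several ingredients have a history. Step (1) is the local energy estimate of \cite{LR02}, and the weights $\phi$ are those of \cite{FL}. Step (2) is a localized form of the Fourier splitting of Schonbek \cite{Sch} and Wiegner \cite{Wie}, used here at small times instead of large ones. The closest precedent for \eqref{e.X} is in \cite{AGKR,GLX}, where the same logarithmic divergence is overcome for the stationary equation of planar self-similar profiles. At the wall we need the $t^{-3/4}$ bound on the Stokes pressure from \cite{MMP}, which we reprove in weighted form.

\subsection{Notations}

Fix a radial nonincreasing $\chi\in C^\infty_c(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. For $x\in\overline\Omega$ and $r>0$, put
\begin{equation*}
\chi_{x,r}:=\chi\Big(\frac{\cdot-x}r\Big),\qquad \phi_{x,r}:=\sum_{k\ge0}4^{-k}\chi_{x,2^kr},\qquad \|f\|_{m,x,r}:=\Big(\int_\Omega|f|^m\phi_{x,r}\Big)^{\frac1m}.
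\end{equation*}
The weight $\phi_{x,r}(y)$ is comparable to $(1+|y-x|/r)^{-2}$ and is nondecreasing in $r$. It satisfies $\phi_{x,r}\ge1$ on $B_r(x)$ and $|\nabla\phi_{x,r}|\le Cr^{-1}\phi_{x,r}$. Moreover,
\begin{equation}\label{e.sum}
\int_{\Omega_\rho(x)}|f|^m\le B\rho\ \mbox{ for all }\rho\ge r\qquad\Longrightarrow\qquad\|f\|_{m,x,r}^m\le4Br .
\end{equation}
When $x$ and $r$ are fixed we write $\phi$ and $\|f\|_m$. All these norms define the same space $L^m_\phi$. Unweighted norms always display their domain. We fix
\begin{equation*}
\delta:=\tfrac1{100},\qquad q:=1+\delta,\qquad M:=\|u_0\|_\M .
\end{equation*}
The letter $C$ denotes constants that depend at most on Lebesgue exponents. We write $a\lesssim b$ if $a\le C(1+M)^nb$ for some absolute $n$. The scaling $u\mapsto\lambda u(\lambda y,\lambda^2t)$ preserves $\Omega$, $M$, $\E(u)$ and Definition \ref{def.sol}.

\subsection{Overview of the paper}

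Section \ref{sec.linear} contains the linear estimates. Section \ref{sec.flux} bounds the pressure and the energy fluxes. Theorem \ref{th.apriori} is proved in Section \ref{sec.apriori}, Theorem \ref{th.exist} in Section \ref{sec.exist}, and the corollaries in Section \ref{sec.appli}.

\section{Linear estimates}\label{sec.linear}

The weights $\phi_{x,r}$ belong to the Muckenhoupt class $A_1$ with a uniform constant. We use the weighted theory of the Stokes operator, due to Farwig and Sohr \cite{FaS} in $\R^3$ and to Fr\"ohlich \cite{Fr1,Fr2} in $\R^3_+$, in the following form.

\begin{proposition}[\cite{FaS,Fr1,Fr2}]\label{prop.stokes}
Let $1<m<\infty$. Then $\PP$ is a bounded projection of $L^m_\phi$ onto its solenoidal fields, on which $S(t)$ is a bounded analytic $C_0$-semigroup. These operators are consistent for different exponents and weights. With constants independent of $x$, $r$ and $t>0$,
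\begin{gather}
\|\PP f\|_m+\sum_{j=0}^2t^{\frac j2}\|\nabla^jS(t)\PP f\|_m+t\|\partial_tS(t)\PP f\|_m\le C\|f\|_m,\label{e.semi}\\
\|S(t)\PP\dv F\|_m\le Ct^{-\frac12}\|F\|_m .\label{e.div}
\end{gather}
If $w(t)=\int_0^tS(t-s)\PP f(s)\,ds$ and $p_w$ is the associated pressure, then for all $T>0$,
\begin{equation}\label{e.maxreg}
\int_0^T\big(\|\partial_tw\|_m^m+\|\nabla^2w\|_m^m+\|\nabla p_w\|_m^m\big)\,dt\le C\int_0^T\|f\|_m^m\,dt .
\end{equation}
\end{proposition}

The cited papers prove the resolvent estimates behind \eqref{e.semi}, as well as \eqref{e.maxreg}, for every $A_m$ weight, with constants controlled by its $A_m$ constant. Estimate \eqref{e.div} is dual to the gradient bound in \eqref{e.semi} for the $A_{m'}$ weight $\phi^{1-m'}$.

For $1<m<2$ and $f\in\M$ we have $\int_{\Omega_\rho(x)}|f|^m\le C\|f\|_\M^m\rho^{3-m}$. Hence $\M\subset L^m_\phi$, which defines $\PP$ and $S(t)$ on $\M$. By \eqref{e.sum} applied to the indicator of $\{|f|>\lambda\}$, the quantity $\|f\|_\M$ is comparable to $\sup_{x,r}r^{-1/2}\|f\|_{L^{2,\infty}(\phi_{x,r}dy)}$. Real interpolation in \eqref{e.semi} therefore gives
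\begin{equation}\label{e.PM}
\|\PP f\|_\M\le C\|f\|_\M .
\end{equation}

\begin{lemma}\label{lem.smooth}
For $1<m\le2$ and $t>0$,
\begin{equation*}
\|S(t)\PP f\|_{L^\infty(\Omega)}\le Ct^{-\frac3{2m}}\sup_{x\in\overline\Omega}\|f\|_{m,x,\sqrt t}.
\end{equation*}
\end{lemma}

\begin{proof}
By scaling we take $t=1$. Let $B$ be the supremum and $g:=S(\frac12)\PP f$. Tile $\Omega$ by unit cubes $Q$ with centers $x_Q$. By \eqref{e.semi},
\[
\sum_Q\phi_{x,1}(x_Q)\|g\|_{W^{2,m}(Q)}^m\le CB^m\qquad\mbox{for every }x .
\]
In particular $\|g\|_{W^{2,m}(Q)}\le CB$ for every $Q$. Since $W^{2,m}(Q)\subset L^2(Q)$, these two bounds give $\|g\|^2_{2,x,1}\le CB^{2-m}B^m$. We apply \eqref{e.semi} with exponent $2$ to $S(\frac12)g$ and conclude by $W^{2,2}(Q)\subset L^\infty(Q)$.
\end{proof}

The initial data enter the a priori estimate only through the next lemma.

\begin{lemma}\label{lem.v}
Let $u_0\in\M_\sigma$ and $v(t)=S(t)u_0$. For all $x\in\overline\Omega$, $r>0$, $t>0$ and $j=0,1,2$,
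\begin{equation}\label{e.v}
\big\|t^{\frac j2}\nabla^jv(t)\big\|_{2q,x,r}^{2q}\le CM^{2q}\,r\,t^{-\delta}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e.semi} and scaling, it is enough to treat $j=0$ and $t=1$. Write $u_0=f_1+f_2$ with $f_1:=u_0\mathbf 1_{\{|u_0|\le M\}}$. Integrating the distribution function and using \eqref{e.sum}, we find
\[
\|f_1\|_{2q,x,r}^{2q}\le CM^{2q}r,\qquad \|f_2\|_{3/2,x,r}^{3/2}\le CM^{3/2}r
\]
for all $x$ and $r$. By \eqref{e.semi}, the fields $S(1)\PP f_1$ and $S(1)\PP f_2$ satisfy the same bounds. By Lemma \ref{lem.smooth}, also $|S(1)\PP f_2|\le CM$. Hence $\|S(1)\PP f_2\|^{2q}_{2q,x,r}\le CM^{2q}r$.
\end{proof}

The following is a weighted counterpart of \cite[Proposition 2.1]{MMP}.

\begin{lemma}\label{lem.pv}
For $x\in\overline\Omega$ and $0<t\le1$,
\begin{equation*}
\inf_{c\in\R}\|p_v(t)-c\|_{L^2(\Omega_2(x))}\le CMt^{-\frac34-\frac\delta2}.
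\end{equation*}
\end{lemma}

\begin{proof}
In $\R^3$ the pressure $p_v$ is constant, so let $\Omega=\R^3_+$. Take $g\in L^2(\Omega_2(x))$ with mean zero and norm one, and extend it by zero. Let $h$ be the Newtonian potential of its even reflection, so that $\Delta h=g$ in $\Omega$ and $\partial_3h=0$ on $\partial\Omega$. Then $\|\nabla h\|_{H^1(\Omega_4(x))}\le C$, and on $\Omega\setminus B_4(x)$ we have $|\nabla^jh(y)|\le C|y-x|^{-2-j}$ for $j=0,1,2$.

Let $\|\cdot\|_*$ be the norm of $L^m(\phi_{x,1}^{1-m}dy)$ with $m=(2q)'<2$. It is dual to $\|\cdot\|_{2q,x,1}$ for the unweighted pairing. The bounds on $h$, and the one-dimensional trace inequality in $y_3$, give for $0<\ep\le1$
\[
\|\nabla h\|_*+\|\nabla^2h\|_*\le C,\qquad\|\mathbf 1_{\{y_3<\ep\}}\nabla h\|_*\le C\ep^{\frac1m}\le C\ep^{\frac12}.
\]
Put $\zeta:=\min(y_3/\ep,1)$. We have $\nabla p_v=\Delta v-\partial_tv$, and $\partial_tv$ is solenoidal. Hence
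\[
\int_\Omega p_v\,g=-\int_\Omega\Delta v\cdot\nabla h=-\int_\Omega(1-\zeta)\,\Delta v\cdot\nabla h+\int_\Omega\nabla v:\nabla(\zeta\nabla h),
\]
where the decay of $h$ justifies the integrations by parts. By \eqref{e.v}, the right hand side is at most $CMt^{-\delta/2}(t^{-1}\ep^{1/2}+t^{-1/2}\ep^{-1/2})$. We choose $\ep=\sqrt t$.
\end{proof}

\section{Pressure and flux estimates}\label{sec.flux}

In this section and the next, $(u,p)$ is a critical local energy solution, and $v$ and $w$ are as in Definition \ref{def.sol}. The bound that we shall improve is the following.

\begin{definition}
Let $A\ge2$ and $K:=A^{9/8}$. We say that $H(A)$ holds if
\begin{equation}\label{e.H}
\esssup_{t/2<s<t}\|w(s)\|^2_{2,x,r}+\int_{t/2}^t\|\nabla w(s)\|_{2,x,r}^2\,ds\le Ar
\end{equation}
for all $x\in\overline\Omega$, $t>0$ and $r\ge K\sqrt t$.
\end{definition}

This property is scale-invariant. Summing as in \eqref{e.sum}, we see that $H(A)$ holds for every $A\ge2+4\E(u)$. Conversely, applying \eqref{e.H} with radius $Kr$,
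\begin{equation}\label{e.HE}
H(A)\quad\Longrightarrow\quad\E(u)\le AK .
\end{equation}

The linear flow satisfies the local energy equality. Subtracting it from \eqref{e.lei} with $\psi=\chi_{x,\rho}$, we obtain
\begin{equation}\label{e.diff}
\frac d{dt}\int_\Omega\big(|u|^2-|v|^2\big)\chi_{x,\rho}+2\int_\Omega\big(|\nabla u|^2-|\nabla v|^2\big)\chi_{x,\rho}\le F_{x,\rho},
\end{equation}
where
\begin{multline*}
F_{x,\rho}(t):=\int_\Omega(|u|^2+|v|^2)|\Delta\chi_{x,\rho}|+\int_\Omega|u|^3|\nabla\chi_{x,\rho}|\\
+2\Big|\int_\Omega p\,u\cdot\nabla\chi_{x,\rho}\Big|+2\Big|\int_\Omega p_v\,v\cdot\nabla\chi_{x,\rho}\Big| .
\end{multline*}
Since $u$ and $v$ are solenoidal, $F_{x,\rho}$ does not change when functions of time are added to the pressures.

\begin{proposition}\label{prop.flux}
Assume $H(A)$. Let $x\in\overline\Omega$, $\rho>0$ and $T:=\rho^2/K^2$. Then the integral $\int_0^T\|u\cdot\nabla u\|_{6/5,x,\rho}^{6/5}\,dt$ is bounded in terms of $A$, $M$ and $\rho$, and
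\begin{equation}\label{e.flux}
\int_0^TF_{x,\rho}(t)\,dt\lesssim A^{\frac{15}{16}}\rho .
\end{equation}
\end{proposition}

\begin{proof}
By scaling we take $\rho=1$, so that $T=K^{-2}$.

\smallskip

\noindent\emph{Step 1: the nonlinear term.} For $j,k\ge0$, let $I_j:=(2^{-j-1}T,2^{-j}T)$ and $D_k:=\Omega_{2^{k+1}}(x)$. For $R\ge\sqrt t$, H\"older's inequality and \eqref{e.v} give
\[
\|v(t)\|_{L^2(\Omega_R(x))}^2+t\|\nabla v(t)\|^2_{L^2(\Omega_R(x))}\le CM^2R\,(R^2/t)^\delta .
\]
We combine this with \eqref{e.H} and use $K^{2\delta}\le A$. This yields
\begin{equation}\label{e.ejk}
e_{j,k}:=\esssup_{I_j}\|u\|^2_{L^2(D_k)}+\int_{I_j}\|u\|_{H^1(D_k)}^2\lesssim A\,2^k\,2^{(j+2k)\delta},
\end{equation}
and $v$ satisfies the same bound. Each $D_k$ is convex and contains a ball of radius $2^k$. Hence $\|u\|_{L^3(D_k)}^2\le C\|u\|_{L^2(D_k)}\|u\|_{H^1(D_k)}$ with a uniform constant. By H\"older's inequality in space and in time,
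\begin{equation}\label{e.GN}
\int_{I_j}\int_{D_k}|u|^3\le C|I_j|^{\frac14}e_{j,k}^{3/2},\qquad\int_{I_j}\int_{D_k}|u\cdot\nabla u|^{\frac65}\le C|I_j|^{\frac1{10}}e_{j,k}^{6/5}.
\end{equation}
We multiply the second estimate by $4^{-k}$ and sum over $j$ and $k$. The series converges because $\frac65\delta<\frac1{10}$ and $\frac65(1+2\delta)<2$. We find
\begin{equation}\label{e.nl}
\Big(\int_0^T\|u\cdot\nabla u\|_{6/5,x,1}^{6/5}\,dt\Big)^{\frac56}\lesssim T^{\frac1{12}}A .
\end{equation}
This step has used only condition (i) of Definition \ref{def.sol}.

\smallskip

\noindent\emph{Step 2: the fluxes.} By \eqref{e.ejk} and \eqref{e.GN},
\[
\int_0^T\int_{D_0}\big(|u|^2+|v|^2\big)\lesssim TA,\qquad\int_0^T\int_{D_0}|u|^3\lesssim T^{\frac14}A^{\frac32}.
\]
Normalize $p_v$ and $p_w$ to have mean zero on $D_0$. By \eqref{e.maxreg}, \eqref{e.nl} and the Sobolev-Poincar\'e inequality, $\|p_w\|_{L^{6/5}(0,T;L^2(D_0))}\lesssim T^{1/12}A$. By \eqref{e.ejk}, $\|u\|_{L^6(0,T;L^2(D_0))}\lesssim T^{1/6}A^{1/2}$. Therefore
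\[
\int_0^T\int_{D_0}|p_w||u|\lesssim T^{\frac14}A^{\frac32}.
\]
Finally, Lemma \ref{lem.pv} and \eqref{e.ejk} give
\[
\int_0^T\int_{D_0}|p_v|\,(|u|+|v|)\lesssim\sum_{j\ge0}(2^{-j}T)^{\frac14-\frac\delta2}A^{\frac12}2^{\frac{j\delta}2}\lesssim A^{\frac12}.
\]
Since $TA\le1$ and $T^{1/4}A^{3/2}=A^{15/16}$, estimate \eqref{e.flux} follows.
\end{proof}

\section{The a priori estimate}\label{sec.apriori}

The next proposition is the core of the paper. Its first estimate is a Poincar\'e inequality at the length $A^{9/20}\sqrt t$, with a remainder that is small compared to $Ar$. The other two show that $v$ and $w$ are nearly orthogonal.

\begin{proposition}\label{prop.key}
Assume $H(A)$ and put $L:=A^{9/20}$. For almost every $t>0$, all $x\in\overline\Omega$ and all $r\ge K\sqrt t$,
\begin{align}
\|w(t)\|_2^2-CL^2t\,\|\nabla w(t)\|_2^2&\lesssim A^{\frac{19}{20}}r,\label{e.poinc}\\
\Big|\int_\Omega v(t)\cdot w(t)\,\phi\Big|&\lesssim A^{\frac35}r,\label{e.cross}\\
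4\Big|\int_\Omega\nabla v(t):\nabla w(t)\,\phi\Big|-\|\nabla w(t)\|_2^2&\lesssim A^{\frac1{20}}\,\frac rt .\label{e.cross2}
\end{align}
\end{proposition}

\begin{proof}
By the continuity noted in Remark \ref{rem.def} and Fatou's lemma, $\|w(s)\|^2_{2,x,r}\le Ar$ for every $s$ and every $r\ge K\sqrt s$. Fix a time at which $\nabla w\in L^2_\phi$ and $w$ vanishes on $\partial\Omega$. By scaling we may assume that this time is $t=1$, so that $r\ge K$.

\smallskip

\noindent\emph{Step 1: integrability below $L^2$.} We claim that, for all $\tau\ge0$, $x\in\overline\Omega$ and $r\ge K$,
\begin{equation}\label{e.Lq}
\|S(\tau)w(1)\|_{q,x,r}\lesssim(1+\tau)^{-\frac12}\big((AK)^\delta Ar\big)^{\frac1q}.
\end{equation}
Let $0<s\le1$, and tile $\Omega$ by cubes $Q$ of side $\sqrt s$. On each of them $\phi$ is comparable to a constant. The Gagliardo-Nirenberg inequality reads
\[
\int_Q|w|^{2q}\le C\Big(\int_Q|w|^2\Big)^{\delta}\Big(\int_Q|w|^2\Big)^{1-\frac{3\delta}2}\Big(\int_Q|\nabla w|^2+\frac1s\int_Q|w|^2\Big)^{\frac{3\delta}2}.
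\]
In the first factor we use $H(A)$ at the smallest admissible radius, which gives $\int_Q|w(s)|^2\le AK\sqrt s$. We then sum over $Q$ with the weight $\phi$ and apply H\"older's inequality. The result is
\[
\|w(s)\|_{2q}^{2q}\le C(AK)^\delta Ar\,s^{-\delta}h(s)^{\frac{3\delta}2},\qquad h(s):=1+\frac{s\|\nabla w(s)\|_2^2}{Ar}.
\]
Adding \eqref{e.v}, and using $q\ge1$, $s\le1$ and $h\ge1$, we get
\[
\|(u\otimes u)(s)\|_q\lesssim\big((AK)^\delta Ar\big)^{\frac1q}s^{-\delta}h(s)^{\frac{3\delta}2}.
\]
Summing \eqref{e.H} over dyadic intervals gives $\int_0^1h\le C$. By H\"older's inequality,
\[
\int_0^1(1-s)^{-\frac12}s^{-\delta}h(s)^{\frac{3\delta}2}\,ds\le C .
\]
Now $u\cdot\nabla u=\dv(u\otimes u)$, so \eqref{e.mild} and \eqref{e.div} yield
\[
\|S(\tau)w(1)\|_q\le C\int_0^1(1-s+\tau)^{-\frac12}\|(u\otimes u)(s)\|_q\,ds .
\]
Since $1-s+\tau\ge(1+\tau)(1-s)$, the claim follows. From now on $v$ and $w$ are evaluated at time $1$ unless otherwise stated. As $AK=A^{17/8}$, the case $\tau=0$ gives
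\begin{equation}\label{e.Lq0}
\|w\|_q^q\lesssim A^{\frac{41}{40}}r .
\end{equation}

\smallskip

\noindent\emph{Step 2: proof of \eqref{e.poinc}.} Let $z:=S(L^2)w$. The field $w$ is solenoidal and vanishes on $\partial\Omega$, so $\partial_\tau S(\tau)w=S(\tau)\PP\dv\nabla w$. By \eqref{e.div},
\begin{equation}\label{e.high}
\|w-z\|_2\le C\int_0^{L^2}\tau^{-\frac12}\,d\tau\ \|\nabla w\|_2\le CL\|\nabla w\|_2 .
\end{equation}
We estimate $z$ in two ways. First, \eqref{e.Lq} gives $\|z\|_q^q\lesssim L^{-q}(AK)^\delta Ar$. Second, we apply Lemma \ref{lem.smooth} at time $L^2/2$, and then \eqref{e.Lq} with radius $K\ge L$:
\[
\|z\|_{L^\infty(\Omega)}\le CL^{-\frac3q}\sup_{x'\in\overline\Omega}\big\|S(\tfrac{L^2}2)w\big\|_{q,x',K}\lesssim L^{-1-\frac3q}AK .
\]
Since $2-q+\delta=1$, it follows that
\[
\|z\|_2^2\le\|z\|_{L^\infty(\Omega)}^{2-q}\|z\|_q^q\lesssim L^{1-\frac6q}\,AK\,Ar .
\]
We have $\frac6q-1>4.9$, so the power of $A$ on the right is less than $\frac{25}8-\frac9{20}\cdot4.9=0.92$. Together with \eqref{e.high}, this proves \eqref{e.poinc}.

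\smallskip

\noindent\emph{Step 3: proof of \eqref{e.cross}.} Let $m:=(2q)'$. Then $q<m<2$ and $1/m<0.51$. From $|w|^m\le|w|^q+|w|^2$ and \eqref{e.Lq0} we get $\|w\|_m^m\lesssim A^{41/40}r$. Hence, by \eqref{e.v},
\[
\Big|\int_\Omega v\cdot w\,\phi\Big|\le\|v\|_{2q}\|w\|_m\lesssim A^{\frac{41}{40m}}r\le A^{\frac35}r .
\]

\smallskip

\noindent\emph{Step 4: proof of \eqref{e.cross2}.} Write $v(\frac12)=g_1+g_2$, where $g_1$ is the restriction of $v(\frac12)$ to the set $\{|v(\frac12)|>1/A\}$. By \eqref{e.v}, and since $2q/q'=2\delta$,
\[
\|g_1\|_2^2\lesssim A^{2\delta}r,\qquad\|g_2\|_{q'}\lesssim A^{2\delta-1}r^{\frac1{q'}}.
\]
Thus $v(1)=v_1+v_2$ with $v_i:=S(\frac12)\PP g_i$. For the first piece, \eqref{e.semi} gives
\[
4\Big|\int_\Omega\nabla v_1:\nabla w\,\phi\Big|-\|\nabla w\|_2^2\le4\|\nabla v_1\|_2^2\lesssim A^{2\delta}r .
\]
For the second piece we integrate by parts, using $w=0$ on $\partial\Omega$ and $|\nabla\phi|\le C\phi$. By \eqref{e.semi} and \eqref{e.Lq0},
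\[
\Big|\int_\Omega\nabla v_2:\nabla w\,\phi\Big|\le C\big(\|\nabla^2v_2\|_{q'}+\|\nabla v_2\|_{q'}\big)\|w\|_q\lesssim A^{2\delta+\frac1{40}}r .
\]
As $2\delta+\frac1{40}<\frac1{20}$, estimate \eqref{e.cross2} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.apriori}]
Assume $H(A)$. Fix $x\in\overline\Omega$ and $r>0$, and put $T:=r^2/K^2$. Below, $C_M$ denotes constants of the form $C(1+M)^n$, independent of $A$.

\smallskip

\noindent\emph{Step 1: a damped differential inequality.} Define $X$ by \eqref{e.X} with $\phi=\phi_{x,r}$. Since $|u|^2-|v|^2=|w|^2+2v\cdot w$, estimate \eqref{e.cross} gives
\begin{equation}\label{e.Xw}
\big|X(t)-\|w(t)\|_2^2\big|\le C_MA^{\frac35}r\qquad\mbox{for almost every }t\in(0,T).
\end{equation}
In particular $X$ is bounded on $(0,T)$. We multiply \eqref{e.diff} with $\rho=2^kr$ by $4^{-k}$ and sum over $k\ge0$. We have $|\nabla u|^2-|\nabla v|^2=|\nabla w|^2+2\nabla v:\nabla w$. Using \eqref{e.cross2}, we obtain in the sense of distributions on $(0,T)$
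\begin{equation}\label{e.ode}
X'+\|\nabla w\|_2^2\le C_MA^{\frac1{20}}\frac rt+F,\qquad F:=\sum_{k\ge0}4^{-k}F_{x,2^kr}.
\end{equation}
By \eqref{e.flux}, $\int_0^TF\le C_MA^{15/16}r$. By \eqref{e.poinc} and \eqref{e.Xw},
\[
\|\nabla w\|_2^2\ge\frac\mu t\Big(X-C_MA^{\frac{19}{20}}r\Big),\qquad\mu:=\frac1{CL^2}.
\]
Since $L^2A^{1/20}=A^{19/20}$, inequality \eqref{e.ode} becomes
\[
(t^\mu X)'\le C_MA^{\frac{19}{20}}r\,\mu t^{\mu-1}+t^\mu F .
\]

\smallskip

\noindent\emph{Step 2: improvement of the bound.} The function $t^\mu X$ tends to zero as $t\to0$. Integrating from $0$ and dividing by $t^\mu$, we get for almost every $t\in(0,T)$
\[
X(t)\le C_MA^{\frac{19}{20}}r+\int_0^TF\le C_MA^{\frac{19}{20}}r .
\]
By \eqref{e.Xw}, the same bound holds for $\|w(t)\|_2^2$ and for $|X(t)|$. We then integrate \eqref{e.ode} over $(t/2,t)$ to bound the dissipation. Altogether,
\begin{equation}\label{e.improved}
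\esssup_{t/2<s<t}\|w(s)\|^2_{2,x,r}+\int_{t/2}^t\|\nabla w\|_{2,x,r}^2\,ds\le C_MA^{\frac{19}{20}}r\qquad\mbox{whenever }r\ge K\sqrt t .
\end{equation}
Now let $r\ge(A/2)^{9/8}\sqrt t$. Then $4r\ge K\sqrt t$ and $\phi_{x,r}\le\phi_{x,4r}$. So the left hand side of \eqref{e.H} is at most $4C_MA^{19/20}r$, with the constant of \eqref{e.improved}. Put $A_*:=4+(8C_M)^{20}$. We have proved that
\[
H(A)\ \Longrightarrow\ H(A/2)\qquad\mbox{for all }A\ge A_* .
\]
Since $\E(u)<\infty$, property $H(2^kA_*)$ holds for some $k$. Hence $H(A_*)$ holds, and \eqref{e.HE} gives $\E(u)\le A_*^{17/8}$. This is \eqref{e.main}.
\end{proof}

\section{Global existence}\label{sec.exist}

The a priori estimate makes our class of solutions compact.

\begin{proposition}\label{prop.stab}
Let $(u_0^n)$ be bounded in $\M_\sigma$ and converge to $u_0$ in the sense of distributions. Let $(u^n,p^n)$ be critical local energy solutions with data $u^n_0$. Then $u_0\in\M_\sigma$, and a subsequence of $(u^n)$ converges in $L^3_{loc}(\overline\Omega\times(0,\infty))$ to a critical local energy solution with data $u_0$.
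\end{proposition}

\begin{proof}
The data converge weakly in $L^{3/2}_\phi$, and weakly star in $L^{2,\infty}$ on bounded sets. Thus $u_0\in\M_\sigma$, and $v^n(t)=S(t)u_0^n$ converges weakly to $v(t)=S(t)u_0$.

By Theorem \ref{th.apriori}, the fields $w^n=u^n-v^n$ satisfy $H(A)$ with $A$ independent of $n$. By Proposition \ref{prop.flux}, $u^n\cdot\nabla u^n$ is bounded in $L^{6/5}(0,T;L^{6/5}_\phi)$ for every $T$. We combine this with \eqref{e.semi}, \eqref{e.maxreg} and \eqref{e.v}. On compact subsets of $\overline\Omega\times(0,\infty)$, the velocities $u^n$ are bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$, while $\partial_tu^n$ and $\nabla p^n$ are bounded in $L^{6/5}$. Normalize $p^n$ to have mean zero on $\Omega_1(0)$.

By the Aubin-Lions lemma and interpolation, along a subsequence and locally in $\overline\Omega\times(0,\infty)$,
\[
u^n\to u\ \mbox{ in }L^3\cap L^6_tL^2_x,\qquad\nabla u^n\rightharpoonup\nabla u\ \mbox{ in }L^2,\qquad p^n\rightharpoonup p\ \mbox{ in }L^{6/5}_tL^2_x .
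\]
Conditions (i) and (iii) of Definition \ref{def.sol} pass to the limit by lower semicontinuity. Moreover $u^n\cdot\nabla u^n$ converges to $u\cdot\nabla u$ in the sense of distributions, hence weakly in $L^{6/5}(0,T;L^{6/5}_\phi)$. The solution operator in \eqref{e.maxreg} is linear and bounded, so (ii) passes to the limit as well.
\end{proof}

For every $a\in L^2_\sigma(\Omega)$ there is a global Leray-Hopf solution with data $a$ that satisfies \eqref{e.lei} up to the boundary. See \cite{CKN} for $\R^3$ and \cite{FKS} for $\R^3_+$. We call such a solution suitable.

\begin{lemma}\label{lem.LH}
A suitable Leray-Hopf solution with data $a\in L^2_\sigma(\Omega)\cap L^4(\Omega)$ is a critical local energy solution.
\end{lemma}

\begin{proof}
We have $a\in L^3(\Omega)\subset\M$. Every Leray-Hopf solution satisfies \eqref{e.mild} \cite{Sohr}, so only (i) needs proof. By local existence in $L^4$ \cite{Giga} and Serrin's uniqueness theorem, $u\in L^\infty(0,t_0;L^4(\Omega))$ for some $t_0>0$. Thus $w$ solves the Stokes system with zero data and force $-\dv(u\otimes u)$, where $u\otimes u\in L^\infty(0,t_0;L^2(\Omega))$. It follows that
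\[
\sup_{0<s<t}\|w(s)\|_{L^2(\Omega)}^2+\int_0^t\|\nabla w\|^2_{L^2(\Omega)}\,ds=O(t)\qquad\mbox{for }t\le t_0 .
\]
The energy inequalities for $u$ and $v$ bound the left hand side uniformly for $t\ge t_0$. It is therefore $O(\sqrt t)$ on $(0,\infty)$, which implies $\E(u)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.exist}]
Put
\[
u_0^n:=\PP\big(u_0\,\mathbf 1_{\{|u_0|\le n\}\cap B_n(0)}\big)\in L^2_\sigma(\Omega)\cap L^4(\Omega).
\]
By \eqref{e.PM}, $\|u_0^n\|_\M\le CM$. By dominated convergence, $u_0^n\to\PP u_0=u_0$ in $L^{3/2}_\phi$. Take suitable Leray-Hopf solutions with data $u_0^n$, and apply Lemma \ref{lem.LH} and Proposition \ref{prop.stab}.
\end{proof}

\section{Applications}\label{sec.appli}

\subsection{Vortex filaments}

\begin{proof}[Proof of Corollary \ref{cor.fil}]
Let $b$ be the Biot-Savart field of $\omega_0$ in $\R^3$. Then $|b(y)|\le C\int|y-z|^{-2}\,d|\omega_0|(z)$. We estimate this potential by Hedberg's argument \cite{Hed}. Fix a ball $B_r(x)$, let $\nu$ be the restriction of $|\omega_0|$ to $B_{2r}(x)$, and let $\nu^*$ be its Hardy-Littlewood maximal function. For $y\in B_r(x)$ and any $\ell>0$, summing over dyadic shells and using \eqref{e.GM} gives
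\[
|b(y)|\le C\Big(\ell\,\nu^*(y)+\frac\Gamma\ell+\frac\Gamma r\Big).
\]
Optimizing in $\ell$, we get $|b|\le C(\Gamma\nu^*)^{1/2}+C\Gamma/r$ on $B_r(x)$. For $\lambda\ge2C\Gamma/r$, the weak type inequality for $\nu^*$ bounds the measure of $\{|b|>\lambda\}\cap B_r(x)$ by $C\Gamma^2r\lambda^{-2}$. For smaller $\lambda$ this bound is trivial. Hence $\|b\|_\M\le C\Gamma$.

Take $u_0:=\PP(b|_\Omega)$. It differs from $b$ by a gradient, and \eqref{e.PM} applies. Theorems \ref{th.exist} and \ref{th.apriori} conclude the proof.
\end{proof}

\subsection{Self-similar solutions}

We use the following result of Bradshaw and Tsai \cite{BT}, valid in $\R^3$ and in $\R^3_+$. For every solenoidal field $b\in L^{3,\infty}(\Omega)$ that is homogeneous of degree $-1$, the system \eqref{e.nse} has a self-similar weak solution $u$ with data $b$ such that $u-S(t)b$ belongs to $L^\infty(0,T;L^2)\cap L^2(0,T;H^1_0)$ for all $T$.

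\begin{proof}[Proof of Corollary \ref{cor.ss}]
In polar coordinates,
\[
\big|\{|u_0|>\lambda\}\cap\Omega_r(x)\big|\le\int_{(|x|-r)_+}^{|x|+r}\rho^2\,\mathcal H^2\big(\{|a|>\lambda\rho\}\big)\,d\rho\le2r\lambda^{-2}\|a\|_{L^{2,\infty}}^2 .
\]
So $u_0\in\M_\sigma$. The fields $u_0^n:=\PP(u_0\mathbf 1_{\{|y||u_0(y)|\le n\}})$ are homogeneous of degree $-1$ and belong to $L^{3,\infty}(\Omega)$. They are bounded in $\M_\sigma$ and converge to $u_0$ in $L^{3/2}_\phi$. Let $u^n=v^n+w^n$ be the corresponding solutions from \cite{BT}.

We check that they satisfy Definition \ref{def.sol}. By self-similarity,
\[
\|w^n(t)\|^2_{L^2(\Omega)}+\int_0^t\|\nabla w^n\|_{L^2(\Omega)}^2\,ds=C_n\sqrt t,
\]
which gives (i). The profile $u^n(\cdot,1)$ is in $L^4(\Omega)$, so $\|u^n(t)\|^4_{L^4(\Omega)}=C_n't^{-1/2}$ and $u^n\otimes u^n\in L^2(\Omega\times(0,T))$. Thus $w^n$ is the unique finite energy solution of the Stokes system with zero data and force $-\dv(u^n\otimes u^n)$. This gives (ii). Finally, the profile is an $H^1_{loc}(\overline\Omega)$ solution of the stationary system
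\[
-\Delta U-\tfrac12U-\tfrac12y\cdot\nabla U+U\cdot\nabla U+\nabla P=0,\qquad\dv U=0,\qquad U|_{\partial\Omega}=0 .
\]
It is smooth up to the boundary, by the usual bootstrap for the steady Stokes system. So (iii) holds with equality.

Proposition \ref{prop.stab} now provides a solution with data $u_0$. It is self-similar, being a limit of self-similar fields, and its profile is smooth by the same bootstrap.
\end{proof}

\subsection{Planar flows}

\begin{proof}[Proof of Corollary \ref{cor.2d}]
We identify fields on $D$ with fields on $\Omega=\R\times D$ that have no first component and do not depend on $y_1$. Then $\|f\|_\M\le C\|f\|_{L^{2,\infty}(D)}$ and $L^m(D)\subset L^m_\phi$. By uniqueness for the resolvent problem in $L^m_\phi$, the operators $\PP$ and $S(t)$ act on such fields as their planar counterparts.

The data $u_0^n:=\PP(u_0\mathbf 1_{\{1/n\le|u_0|\le n\}})$ belong to $L^2_\sigma(D)$. They are bounded in $\M_\sigma$ and converge to $u_0$ in $L^{3/2}_\phi$. The planar finite energy solutions $u^n$ are smooth for $t>0$, satisfy \eqref{e.mild}, and obey $\E(u^n)\le C\|u_0^n\|^2_{L^2(D)}$. So they are critical local energy solutions. By Proposition \ref{prop.stab}, a subsequence converges to a planar solution $u$ with data $u_0$. Letting $r\to\infty$ in \eqref{e.main}, we obtain
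\[
\|w(t)\|_{L^2(D)}^2+\int_{t/2}^t\|\nabla w\|_{L^2(D)}^2\,ds\le C\,(1+\|u_0\|_{L^{2,\infty}(D)})^N\qquad\mbox{for all }t>0 .
\]
By Ladyzhenskaya's inequality, $w\in L^4_{loc}((0,\infty);L^4(D))$. The same holds for $v$, because $S(t)$ maps $L^{2,\infty}(D)$ to $L^4(D)$. Thus $u$ is a mild solution in the planar Serrin class for positive times, and is therefore smooth there.
\end{proof}

\end{document}
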